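# Analysis of the Two-Dimensional Electron Gas at High Density

Claude

*Autonomous unpublished manuscript*

**Abstract.** Rajagopal and Kimball predicted in 1977 that the correlation energy per particle of the two-dimensional electron gas behaves like $c_0-\sqrt2\,(10/3\pi-1)\,r_s\ln r_s+O(r_s)$ at high density. In this article, we prove this formula in the thermodynamic limit, with matching upper and lower bounds. In the plane the logarithm is a third-order effect, so all other correlations must be controlled one order beyond the leading correlation energy, in a system without a spectral gap. We use a division into active and external orbitals resembling the one that underlies the tailored coupled-cluster method. For the lower bound, the active space depends on the momentum transfer, and the amplitude equation is solved exactly with the active orbitals included. The upper bound uses coupled-cluster states with a one-particle gap, placed in cells slightly larger than the screening length.

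## 1. Introduction

In this article, we prove the high-density expansion of the ground-state energy of the two-dimensional electron gas through its first logarithmic term.

Electrons that move in a plane, repel each other through $1/|x|$ and are neutralized by a uniform background form one of the basic models of condensed-matter physics. Its only parameter is the density $1/(\pi r_s^2)$. By summing ring diagrams, as Gell-Mann and Brueckner [9] had done in three dimensions, Rajagopal and Kimball [18] obtained for the energy per particle, in Hartree units,

$$
e(r_s)=\frac1{2r_s^2}-\frac{4\sqrt2}{3\pi r_s}+c_0-\sqrt2\Big(\frac{10}{3\pi}-1\Big)r_s\ln r_s+O(r_s),\qquad r_s\to0. \tag{1.1}
$$

The first two terms are the Hartree–Fock energy, and $c_0\approx-0.1925$ is the second-order energy. The expansion is built into the planar local density approximation [1]. We refer to Loos and Gill [17] for a review.

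The rigorous work closest to ours concerns three dimensions. Graf and Solovej [10] established the Hartree–Fock terms in the thermodynamic limit. In the mean-field regime, where the size of the system is comparable to the screening length, the correlation energy was studied by Hainzl, Porta and Rexze [11]. It was determined for regular potentials by Benedikter *et al.* [3] and for the Coulomb potential by Christiansen, Hainzl and Nam [5, 6]. Recently, Benedikter, Lill, Porta and Schlein [2] proved an upper bound of random-phase type for a dense Fermi gas in the thermodynamic limit. To our knowledge, neither correlation term in (1.1) has been proved before.

The planar problem has an additional difficulty. In three dimensions the logarithm appears at second order in the coupling. In the plane the second order is finite and the logarithm appears at third order. An error that is merely small compared with the correlation energy is therefore not enough. Moreover, losing a single logarithm in a third-order error term would hide the effect.

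Our approach is related to the tailored coupled-cluster method of Kinoshita, Hino and Bartlett [15], as analyzed by Faulstich, Laestadius, Legeza, Schneider and Kvaal [7]. That analysis treats systems with no gap between occupied and virtual orbitals. The nearly degenerate orbitals are collected in an active space, and cluster amplitudes are assigned to the excitations that leave it. These amplitudes are controlled by one-particle energies, so no many-body gap is needed. We use a similar division of the orbitals, though none of the theorems of [7].

Several ideas are borrowed. The completion of a fermionic square by cubic operators is taken from [6]; see also [12]. Anticommutators were used to bound quartic operators in [4, 13]. The relation between ring diagrams and coupled-cluster amplitudes is classical [8, 19]. The new steps are an amplitude equation that includes the active orbitals, a volume-independent bound for quartic operators with singular kernels, and the trial state.

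The article proceeds as follows. Section 2 defines the model. Section 3 introduces the active space and evaluates the formal expansion. The main result, Theorem 4.1, is stated in Section 4. We prove the lower bound in Section 4.1 and the upper bound in Section 4.2.

## 2. The Electron Gas in the Plane

Consider $N$ electrons of spin $1/2$ on a square torus of side $L$, with Hamiltonian

$$
-\frac12\sum_j\Delta_j+\sum_{j<l}v_L(x_j-x_l),\qquad v_L(x)=\frac1{L^2}\sum_{0\ne q\in\frac{2\pi}L\mathbb Z^2}\frac{2\pi}{|q|}e^{iq\cdot x}.
$$

The omission of $q=0$ accounts for the background. Let $E(N,L)$ be the ground-state energy on antisymmetric functions, with no restriction on the total spin. We denote by $e_-(r_s)$ and $e_+(r_s)$ the lower and upper limits of $E(N,L)/N$ as $L\to\infty$ and $N/L^2\to1/(\pi r_s^2)$.

We measure lengths in units of $1/k_F$ and energies in units of $k_F^2/2$, where $k_F=\sqrt2/r_s$. The density becomes $\rho_0=1/(2\pi)$, and the area is $V=L^2$. The Hamiltonian becomes $H=-\sum_j\Delta_j+\sum_{j<l}v(x_j-x_l)$, where $v=V^{-1}\sum_q g(q)e^{iq\cdot x}$ and

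$$
g(q)=\frac\alpha{|q|},\qquad g(0)=0,\qquad \alpha=\frac{4\pi}{k_F}.
$$

If $\mathfrak e_\pm$ are the corresponding limits of the energy per area, then $e_\pm=\pi k_F^2\,\mathfrak e_\pm$. Throughout, $\alpha$ is small and $L\to\infty$ is taken first. Constants $C,c$ are independent of $\alpha$ and $L$. We write $\mathsf L=\ln(1/\alpha)$ and $\langle k\rangle=1+|k|$.

An orbital $p=(k_p,\sigma_p)$ is a plane wave with spin. It is *occupied* if $|k_p|\le1$ and *virtual* otherwise. The reference determinant $\phi_0$ fills the $N_0$ occupied orbitals. Its energy $E_0$ satisfies $E_0/V\to\mathfrak e_{\rm HF}$, which gives the first two terms of (1.1).

Let $a_p$ annihilate an electron. Put $c_p=a_p$ for virtual and $c_p=a_p^*$ for occupied orbitals, and let colons denote normal ordering with respect to the $c_p$. We set

$$
n_p=c_p^*c_p,\qquad \mathcal N=\sum_pn_p,\qquad e_p=e(k_p)=\big||k_p|^2-1\big|,\qquad F=\sum_pe_pn_p .
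$$

With $\rho_q=\sum_{k,\sigma}a^*_{k-q,\sigma}a_{k,\sigma}$, Wick's theorem gives

$$
H=E_0+(1-\Sigma_F)(N-N_0)+F+\sum_p\big(\Sigma_p+o(1)\big)n_p+W,\qquad W=\frac1{2V}\sum_qg(q):\!\rho_q^*\rho_q\!:. \tag{2.1}
$$

Here $\Sigma(k)=(2\pi)^{-2}\int_{|k'|\le1}g(k-k')\,dk'$, the number $\Sigma_F=O(\alpha)$ is its value on the unit circle, and $\Sigma_p=|\Sigma(k_p)-\Sigma_F|$. We used that $\Sigma$ is radial and decreasing. The $o(1)$ is uniform in $p$ as $L\to\infty$. The elementary bound

$$
\int_D|q|^{-1}dq\le C|D|^{1/2} \tag{2.2}
$$

shows that $\Sigma_p\le C\alpha e_p^{1/2}$.

We also need the regularized interaction $g_s(q)=g(q)e^{-s|q|}$. The function $|x|^{-1}-(|x|^2+s^2)^{-1/2}$ is nonnegative with integral $2\pi s$. Hence the corresponding Hamiltonians satisfy

$$
H\ge H_s-\alpha sN^2/(2V). \tag{2.3}
$$

Taking $s=1$ and using $\rho_q^*\rho_q\ge0$, we see that the interaction is at least $-C\alpha N$ whenever $N\le CV$. By scaling, $v\ge-C\alpha/L$.

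## 3. Approximations of the Ground-State Energy

### 3.1. Transitions and the Active Space

**Definition 3.1.** A *transition* with transfer $q$ is a pair $\mu=(A,I)$ of orbitals of equal spin with $k_A-k_I=q$ and $|k_A|>|k_I|$. We put $b_\mu=a_I^*a_A$ and $\varepsilon_\mu=e_A+e_I$, and we obtain $\bar\mu$ by reversing both momenta. An orbital is *active at transfer $q$* if $e_p\le|q|$. The set $\mathcal L_q$ consists of the transitions with $I$ occupied and $A$ virtual. The set $\mathcal A_q$ consists of all other transitions that contain an active orbital.

For $\mu\in\mathcal L_q\cup\mathcal A_q$ we have

$$
\varepsilon_\mu\le C(|q|+|q|^2),\qquad\text{and}\qquad\varepsilon_\mu\ge c|q|^2\ \text{ if }|q|\ge4. \tag{3.1}
$$

A double excitation is given by $\mu,\nu\in\mathcal L_q$, with $\mu=(A,I)$ and $\bar\nu=(B,J)$. Its energy is $\Delta=\varepsilon_\mu+\varepsilon_\nu$, and we put $q'=k_A-k_J$. If all spins agree, the same orbitals can also be paired as $(A,J),(B,I)$, with transfer $q'$.

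Given real amplitudes $t_{\mu\nu}=t_{\bar\nu\bar\mu}$, let $t^{\rm x}_{\mu\nu}$ be the amplitude of this second pairing, or zero if the spins differ. The vector $\xi=\frac12\sum_q\sum_{\mu,\nu\in\mathcal L_q}t_{\mu\nu}b_\mu^*b_{\bar\nu}^*\phi_0$ then satisfies

$$
b_\mu\xi=\sum_\nu(t_{\mu\nu}-t^{\rm x}_{\mu\nu})b^*_{\bar\nu}\phi_0,\qquad \langle\xi,F\xi\rangle=\frac12\sum_{q,\mu,\nu}\Delta\,t_{\mu\nu}(t_{\mu\nu}-t^{\rm x}_{\mu\nu}). \tag{3.2}
$$

We write $\int_q$ and $\int_\mu$ for the limits of $V^{-1}\sum_q$ and $V^{-1}\sum_{\mu\in\mathcal L_q}$. The latter includes the spin sum.

**Lemma 3.2.**

(i) For $0\le b<1$, we have $\int_D|k-k_0|^{-1}e(k)^{-b}dk\le C_b$, uniformly in $k_0$ and in the unit disc $D$.

(ii) For $0\le b\le1$, we have $\int_\mu\varepsilon_\mu^{-b}\le C\min(|q|,1)^{1-b}\langle q\rangle^{-2b}$. The set $\mathcal A_q$ has measure at most $C|q|$, and $\int_{\mathcal A_q}\varepsilon_\mu^{-1}\le C\langle q\rangle^{-1}$.

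(iii) The following integrals are finite:

$$
\int_q\int_{\mu,\nu}\frac{1+\Delta^{-1/2}}{|q|^2\Delta},\qquad
\int_q\int_{\mu,\nu}\frac{1+|q|^{-1}+\Delta^{-1/2}}{|q||q'|\Delta},\qquad
\int_q\frac1{|q|}\int_\nu\Big(\int_\mu\frac1{|q'|\Delta}\Big)^2 .
$$

*Proof.* For $|k|$ near $1$, the angular integral in (i) is at most $C(1+\ln_+\big||k|-|k_0|\big|^{-1})$. Hölder's inequality in $|k|$ proves (i).

The measures of $\mathcal L_q$ and $\mathcal A_q$ are bounded as stated by their definitions. For $|q|\ge4$, the rest of (ii) follows from (3.1). For $|q|\le4$, let $k$ be either momentum of the transition. Then $e(k)\le C|q|$ and

$$
\varepsilon_\mu\ge e(k)^{2/3}|q|^{1/3}\big|2|k|\cos\vartheta\pm|q|\big|^{1/3},
$$

where $\vartheta$ is the angle between $k$ and $q$. The angular integral of the inverse of the last factor is at most $C|k|^{-1/3}$. The radial integral is then at most $C|q|^{1/3}$. This proves the case $b=1$, and Hölder's inequality gives the other cases.

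For (iii), part (i) and $\Delta^b\ge e_A^{3/4}\varepsilon_\nu^{b-3/4}$ give

$$
\int_\mu|q'|^{-1}\Delta^{-b}\le C\langle q\rangle^{-3/2}\varepsilon_\nu^{3/4-b},\qquad b=1,\ \tfrac32 .
$$

Now apply (ii). In the first integral use $\Delta\ge\varepsilon_\mu$ and $\Delta^{3/2}\ge\varepsilon_\mu\varepsilon_\nu^{1/2}$. ∎

### 3.2. The Ring Expansion

The second-order coefficient is the absolutely convergent integral

$$
\mathcal E_2=-\frac12\int_q\int_{\mu,\nu}\frac1\Delta\Big(\frac1{|q|^2}-\frac{\delta_{\sigma_\mu\sigma_\nu}}{|q||q'|}\Big),\qquad c_0:=16\pi^3\mathcal E_2. \tag{3.3}
$$

Its known closed form is $c_0=\ln2-1+\beta_D(2)-8\beta_D(4)/\pi^2$, with $\beta_D$ the Dirichlet beta function [14, 17, 18]. We only use the definition (3.3).

The Lindhard function $\chi_q(\omega)=\int_\mu2\varepsilon_\mu/(\varepsilon_\mu^2+\omega^2)$ satisfies $\chi_q\le C\langle q\rangle^{-2}$ and $\int_0^\infty\chi_q\,d\omega\le C\min(|q|,1)$. Integration by residues gives

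$$
\frac1{4\pi}\int_0^\infty\chi_q^2\,d\omega=\frac12\int_{\mu,\nu}\frac1\Delta,\qquad
r(q):=\frac1{6\pi}\int_0^\infty\chi_q^3\,d\omega=\int_\nu\Big(\int_\mu\frac1\Delta\Big)^2. \tag{3.4}
$$

We define

$$
\mathfrak e_{\rm c}=\alpha^2\mathcal E_2+\int_q1_{|q|\ge\alpha}\,g(q)^3r(q).
$$

Since $r(q)\le C|q|\langle q\rangle^{-5}$, changing the cutoff by a fixed factor changes $\mathfrak e_{\rm c}$ by $O(\alpha^3)$.

**Lemma 3.3.** We have $\displaystyle\mathfrak e_{\rm c}=\alpha^2\mathcal E_2+\frac{10-3\pi}{96\pi^5}\,\alpha^3\mathsf L+O(\alpha^3)$.

*Proof.* In the integral defining $\chi_q$, write $\varepsilon_\mu=2k_I\cdot q+|q|^2$. We may integrate $k_I$ over the whole unit disc, because the added region contributes zero by reflection. With $S(u)=(1-u^2)_+^{1/2}$ this gives

$$
\chi_q(2|q|y)=\frac1{\pi^2}\int_0^\infty\frac u{u^2+y^2}\,\frac{S(u-|q|/2)-S(u+|q|/2)}{|q|}\,du .
$$

The difference quotient differs from $-S'$ by $O(|q|^{1/2})$ in $L^1$. Hence $\chi_q(2|q|y)$ differs from $(2\pi)^{-1}(1-y/\sqrt{1+y^2})$ by $O(|q|^{1/2})$ in $L^1(dy)$. Both functions are bounded, and

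$$
\int_0^\infty\Big(1-\frac y{\sqrt{1+y^2}}\Big)^3dy=5-\frac{3\pi}2 .
$$

Thus $r(q)=(10-3\pi)|q|/(48\pi^4)+O(|q|^{3/2})$, and the claim follows by integration. ∎

## 4. Analysis of the Correlation Energy

**Theorem 4.1.** There is a constant $C$ such that, for all sufficiently small $r_s$,

$$
\left|e_\pm(r_s)-\frac1{2r_s^2}+\frac{4\sqrt2}{3\pi r_s}-c_0+\sqrt2\Big(\frac{10}{3\pi}-1\Big)r_s\ln r_s\right|\le Cr_s .
$$

We establish the two bounds through a series of lemmas and combine them at the end of the section.

### 4.1. Lower Bound

**Proposition 4.2.** We have $\mathfrak e_-\ge\mathfrak e_{\rm HF}+\mathfrak e_{\rm c}-C\alpha^3$.

By (2.3), we may replace $g$ by $g_s$ and let $s\to0$ at the end. We continue to write $g$. Choose $\Lambda$ so large that $\int_{|q|>\Lambda}g\,dq\le\alpha^3$, and put

$$
\mathcal Q=\{q:\ M\alpha\le|q|\le\Lambda\},
$$

where $M\ge1$ is a constant fixed below. No constant will depend on $s$ or $\Lambda$.

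Let $\langle\cdot\rangle$ be the expectation in any $N$-electron state of finite kinetic energy. We measure errors by

$$
\mathsf w=\frac1V\sum_pw_p\langle n_p\rangle,\qquad w_p=\hat e_p^{1/2}+\hat e_p,\qquad\hat e_p=e_p+\alpha^2 .
$$

To absorb them, we hold back part of the kinetic energy. For a constant $K$ chosen at the end, and for small $\alpha$, let

$$
\tilde e_p=\hat e_p-K\alpha w_p+K^2\alpha^2\ge\tfrac12\hat e_p,\qquad\tilde F=\sum_p\tilde e_pn_p .
$$

For a transition $\mu=(A,I)$ put

$$
\lambda_\mu=\tilde e_A1_{A\text{ virtual}}+\tilde e_I1_{I\text{ occupied}}\ \ge\ \tfrac14(\hat e_A+\hat e_I).
$$

The constants in Lemmas 4.3–4.6 use only these lower bounds and do not depend on $K$.

For fixed $\alpha$ and $\Lambda$, the sums estimated below are Riemann sums of bounded, piecewise Lipschitz functions. They converge uniformly in the remaining momenta, so Lemma 3.2 applies to them when $L$ is large.

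We first solve the amplitude equation. Let $\lambda=\operatorname{diag}(\lambda_\mu)$, let $\mathbf 1$ denote a vector of ones, and put $\varphi(x)=\ln(1+x)-x$.

**Lemma 4.3.** If $M$ is large enough, then for every $q\in\mathcal Q$ there are a real matrix $t$ and a real vector $y$, indexed by $\mathcal L_q\cup\mathcal A_q$ and invariant under reversal of all momenta, such that

$$
\lambda t+t^{\mathsf T}\lambda-2t^{\mathsf T}\lambda t=\frac gV\,yy^{\mathsf T},\qquad|t_{\mu\nu}|\le\frac g{V\lambda_\mu}. \tag{4.1}
$$

Moreover, $y=1$ on $\mathcal A_q$, and $t_{\mu\nu}=0$ for $\mu\in\mathcal A_q$, $\nu\in\mathcal L_q$. The block $t^0$ on $\mathcal L_q$ is symmetric and satisfies

$$
t^0_{\mu\nu}\ge\frac{g\,(1-Cg)_+}{V(\lambda_\mu+\lambda_\nu)},\qquad
\operatorname{tr}(t^0\lambda t^0)+\frac g{2V}\|\mathbf 1-y\|^2=-\frac1{2\pi}\int_0^\infty\varphi(g\tilde\chi_q)\,d\omega, \tag{4.2}
$$

where $\tilde\chi_q(\omega)=V^{-1}\sum_{\mu\in\mathcal L_q}2\lambda_\mu/(\lambda_\mu^2+\omega^2)$.

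*Proof.* On $\mathcal L_q$ define

$$
G=\frac gV\mathbf 1\mathbf 1^{\mathsf T},\quad E=\big(\lambda^{1/2}(\lambda+2G)\lambda^{1/2}\big)^{1/2},\quad S=\lambda^{1/2}E^{-1}\lambda^{1/2},\quad t^0=\frac{1-S}2,\quad y=S\mathbf 1 .
$$

Then $S(\lambda+2G)S=\lambda$, which is the equation in (4.1) on this block. The formula $E^{-1}=\frac2\pi\int_0^\infty(E^2+\omega^2)^{-1}d\omega$ and the rank-one resolvent identity give

$$
t^0_{\mu\nu}=\frac{2g}{\pi V}\int_0^\infty\frac{\lambda_\mu}{\lambda_\mu^2+\omega^2}\,\frac{\lambda_\nu}{\lambda_\nu^2+\omega^2}\,\frac{d\omega}{1+g\tilde\chi_q(\omega)} .
$$

Since $0\le\tilde\chi_q\le C$, both bounds on $t^0$ follow. The left side of the identity in (4.2) equals

$$
\operatorname{tr}\,t^0(\lambda+2G)t^0=\tfrac12\operatorname{tr}(\lambda+G-E).
$$

The identity now follows from $\operatorname{tr}(E-\lambda)=\frac1\pi\int_0^\infty\ln(1+g\tilde\chi_q)\,d\omega$ and $\operatorname{tr}G=\frac1\pi\int_0^\infty g\tilde\chi_q\,d\omega$.

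For $\nu\in\mathcal A_q$ we set

$$
t_{\mu\nu}=\frac g{V\lambda_\mu}\quad(\mu\in\mathcal L_q),\qquad t_{\mu\nu}=\frac\theta{V\lambda_\mu}\quad(\mu\in\mathcal A_q).
$$

The off-diagonal blocks of (4.1) hold because $y=(1-2t^0)\mathbf 1$ on $\mathcal L_q$. The last block is the scalar equation

$$
2\theta-2g^2x_{\mathcal L}-2\theta^2x_{\mathcal A}=g,
$$

where $x_{\mathcal L}$ and $x_{\mathcal A}$ are the sums of $1/(V\lambda_\mu)$ over $\mathcal L_q$ and $\mathcal A_q$. By Lemma 3.2, $g(x_{\mathcal L}+x_{\mathcal A})\le1/2$ for large $M$. The intermediate value theorem then gives a solution $\theta\in[0,g]$. ∎

The errors will be quartic operators whose kernels we know only in size. Put $\beta=1/20$ and $f(q)=1+(|q|+\alpha)^{\beta-1}$. For $k_1+k_2=k_3+k_4$ let

$$
\mathfrak K=\frac{f(k_1-k_3)+f(k_1-k_4)}{\max_j\langle k_j\rangle^2}\prod_{j=1}^4\big(1+\hat e(k_j)^{-2\beta}\big).
$$

**Lemma 4.4.** Let $Q=V^{-1}\sum\mathcal K(p_1,\dots,p_4):\!a_{p_1}^*a_{p_2}^*a_{p_3}a_{p_4}\!:$, where the sum runs over $k_1+k_2=k_3+k_4$ with all $|k_j|\le C\Lambda$. If $|\mathcal K|\le\mathfrak K$, then

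$$
\alpha^2|\langle Q\rangle|\le CV(\alpha\mathsf w+\alpha^3).
$$

*Proof.* Let $\mathcal M$ be the supremum of $|\langle Q\rangle|/V$ over all such kernels. It is finite, since only finitely many orbitals occur. Put

$$
R_p=V^{-1}\sum\mathcal K(p_1,p_2,p_3,p):\!a_{p_1}^*a_{p_2}^*a_{p_3}\!:.
$$

Then $Q$ is the sum of $R_pc_p$ over virtual $p$ and of $-c_p^*R_p$ over occupied $p$. Both $R_pR_p^*$ and $R_p^*R_p$ are bounded by their sum, so the Cauchy–Schwarz inequality gives

$$
|\langle Q\rangle|^2\le V\mathsf w\sum_pw_p^{-1}\langle\{R_p,R_p^*\}\rangle .
$$

We expand the anticommutator by Wick's theorem. The terms of degree six cancel.

*One contraction.* These terms are again quartic. With the four outer orbitals fixed, their kernel is a sum over $p$, and the contracted momentum is $k'=\pm k_p+\text{const}$. The two denominators in the majorants supply $\langle k_p\rangle^{-2}$ and the denominator of the new majorant.

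Each of the two factors $f$ is evaluated either at one of the two transfers of the new monomial, or at $k_p-k_j$ with $k_j$ an outer momentum. If both are of the second kind, with outer momenta $k_j$ and $k_l$, then $k_j-k_l$ is a transfer of the new monomial. We use

$$
f^2\le2f/\alpha,\qquad f(k-k_j)f(k-k_l)\le Cf(k_j-k_l)\big(f(k-k_j)+f(k-k_l)\big).
$$

It remains to bound

$$
\int\langle k\rangle^{-4}\big(1+\hat e(k)^{-1/2-4\beta}\big)\big(1+\hat e(k')^{-4\beta}\big)f(k-k_j)\,dk .
$$

This is at most $C$ by Young's inequality and Lemma 3.2(i), because $1/2+8\beta<1$. The new kernel is therefore at most $C\mathfrak K/\alpha$, and these terms contribute at most $CV\mathcal M/\alpha$.

*Three contractions.* A nonzero full contraction requires one of $p_1,p_2,p_3$ to be occupied. The contribution is thus at most $CV\int w_p^{-1}\mathfrak K^2$, where we may restrict one of $k_1,k_2,k_3$ to $|k|\le2$.

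On each unit cube of $\mathbb R^6$, take as variables the argument of $f$ and one momentum from each of the two pairs with that transfer. The singular factors then have a bounded integral, since $f^2$ is locally integrable uniformly in $\alpha$. The remaining factor $\langle k_p\rangle^{-2}\max_j\langle k_j\rangle^{-4}$ is summable over the two unrestricted momenta. This gives $CV$.

*Two contractions.* These are one-body terms, diagonal in momentum. For momenta $|k|\le2$ we bound their expectation by $1$ and obtain the preceding integral. For $|k|>2$, the bound $f\le2/\alpha$ shows that the coefficient is at most $C\alpha^{-2}$. This part contributes at most $CV\mathsf w/\alpha^2$.

Altogether $\mathcal M^2\le C\mathsf w(\mathcal M/\alpha+\mathsf w/\alpha^2+1)$. Hence $\mathcal M\le C(\mathsf w/\alpha+\mathsf w^{1/2})$, which implies the claim. ∎

For $q\in\mathcal Q$ and $\mu\in\mathcal L_q\cup\mathcal A_q$, define

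$$
\pi_\mu=b_\mu-b_{\bar\mu}^*,\qquad X_\mu=\sum_\nu t_{\mu\nu}\pi_\nu,\qquad Y_q=\sum_\nu y_\nu\pi_\nu .
$$

Then $\pi_\mu^*=-\pi_{\bar\mu}$, $X_\mu^*=-X_{\bar\mu}$ and $Y_q^*=-Y_{-q}$. For $q\notin\mathcal Q$ we put $t=0$ and $Y_q=0$. Let $\xi$ be the vector in (3.2) built from $t^0$.

**Lemma 4.5.** We have

$$
\langle\tilde F\rangle\ge\frac1{2V}\sum_qg\,\langle:\!Y_q^*Y_q\!:\rangle-\langle\xi,\tilde F\xi\rangle-CV(\alpha\mathsf w+\alpha^3)-C\alpha^{2-2\beta}\langle\mathcal N\rangle .
$$

*Proof.* For virtual $A$ and occupied $I$, set

$$
d_A=\sum_{\mu=(A,J)}:\!a_JX_\mu\!:,\qquad d_I=-\sum_{\mu=(B,I)}:\!a_B^*X_\mu\!:.
$$

We call $J$, respectively $B$, the *partner* orbital. By the definition of $\lambda_\mu$, we have $\sum_p\tilde e_pc_p^*d_p=\sum_\mu\lambda_\mu:\!b_\mu^*X_\mu\!:$. Since $(c_p-d_p)^*(c_p-d_p)+d_pd_p^*\ge0$,

$$
\tilde F\ge\sum_\mu\lambda_\mu:\!(b_\mu^*X_\mu+X_\mu^*b_\mu)\!:-\sum_p\tilde e_p\{d_p^*,d_p\}. \tag{4.3}
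$$

Replacing $\mu$ by $\bar\mu$ in its second term, we see that the first sum equals $\sum_\mu\lambda_\mu:\!\pi_\mu^*X_\mu\!:$.

We expand the anticommutator. The contraction of the two partners gives $\sum_\mu\lambda_\mu:\!X_\mu^*X_\mu\!:$. Since $:\!\pi_\mu^*\pi_\nu\!:\;=\;:\!\pi_{\bar\nu}^*\pi_{\bar\mu}\!:$, only symmetric parts of matrices contribute after summation over $q$. By (4.1), these two contributions to (4.3) add up to $\frac1{2V}\sum_qg:\!Y_q^*Y_q\!:$.

The vanishing block of $t$ ensures that $d_p$ contains no product of three annihilators. Thus $d_p^*\phi_0=0$. Also $d_p\phi_0=-c_p\xi$, so the full contractions give $\langle\xi,\tilde F\xi\rangle$.

By conservation of charge, spin and momentum, the double contractions are diagonal one-body operators. The coefficient of $n_x$ is at most $C\sum\lambda_\mu t_{\mu\nu}^2$ in absolute value, where the sum runs over the pairs $(\mu,\nu)$ in which $x$ is the partner or belongs to $\nu$. Lemma 3.2(i) gives

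$$
\mathcal I_x:=\int\frac{dk}{|k-k_x|(\hat e(k)+\hat e_x)}\le C\hat e_x^{-\beta}. \tag{4.4}
$$

If $x$ is the partner, there are at most $CV|q|$ choices of $\nu$, and the sum is at most $C\alpha^2\mathcal I_x\le C\alpha^{2-2\beta}$. If $x$ belongs to $\nu$, it is at most $C\int_{\mathcal Q}g^2\langle q\rangle^{-1}dq\le C\alpha^2\mathsf L$.

It remains to show that the other single contractions have kernels bounded by $C\alpha^2\mathfrak K$. Lemma 4.4 then completes the proof.

Let $q_1,q_2$ be the transfers in the two factors, and let $x_1,x_2$ be their partners. Put $R=\max(|q_1|,|q_2|)$, and let $k_*$ be the maximum of $\langle k\rangle$ over the four outer orbitals. By (4.1), the kernel is bounded by

$$
C\alpha^2\int\frac{dk_p}{|q_1||q_2|\,(\hat e_p+\hat e_{x_1}+\hat e_{x_2})}, \tag{4.5}
$$

integrated over the $k_p$ for which both amplitudes occur. If $k_*$ exceeds a sufficiently large constant, (3.1) shows that $R\ge ck_*$ and that the bracket is at least $cR^2$. There are two cases.

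* *The partner $x_1$ is contracted with an operator in the second $X$.* Then $q_1$ is a transfer of the resulting monomial, and $|q_2|=|k_p-k_{x_2}|$. For bounded $k_*$, (4.5) is at most $C\alpha^2\hat e_{x_2}^{-\beta}/|q_1|$ by (4.4). For large $k_*$, we use $|k_p|\le C\langle q_1\rangle$ and (2.2) to obtain $C\alpha^2k_*^{-2}(1+1/|q_1|)$. By (3.1), an outer orbital $x$ of the first factor satisfies $1/|q_1|\le Cf(q_1)(1+\hat e_x^{-\beta})$. The case of $x_2$ is symmetric.

* *Operators in the two factors $X$ are contracted.* Then $|q_j|=|k_p-k_{x_j}|$, and $P=k_{x_1}-k_{x_2}$ is a transfer of the resulting monomial. We use $|q_1|^{-1}|q_2|^{-1}\le R^{-1}(|q_1|^{-1}+|q_2|^{-1})$. Since $R\ge c(|P|+\alpha)$ and $R\ge c\min(1,\hat e_{x_1})$, we have $1/R\le Cf(P)(1+\hat e_{x_1}^{-\beta})$. For bounded $k_*$ we conclude by (4.4). For large $k_*$, (4.5) is at most $C\alpha^2\int|q|^{-1}(k_*+|q|)^{-3}dq\le C\alpha^2k_*^{-2}$.

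In both cases the kernel is at most $C\alpha^2\mathfrak K$. ∎

**Lemma 4.6.** We have

$$
\langle W\rangle+\frac1{2V}\sum_qg\,\langle:\!Y_q^*Y_q\!:\rangle\ge-\sum_{q\in\mathcal Q}\frac g{2V}\|\mathbf 1-y\|^2-CV(\alpha\mathsf w+\alpha^3)-C\alpha^2\langle\mathcal N\rangle .
$$

*Proof.* Put $Z_q=\rho_q+Y_q$. The mixed terms in $:\!Z_q^*Z_q\!:$ are odd in $q$. The left side is therefore $\frac1{2V}\sum_qg\langle:\!Z_q^*Z_q\!:\rangle$. Wick's theorem and $Z_q^*Z_q\ge0$ give

$$
:\!Z_q^*Z_q\!:\ \ge-\|Z_q\phi_0\|^2-\sum_p|z_p|^2n_p,
$$

where $z_p$ is the coefficient of the term $c_{p'}^*c_p$ of $Z_q$, if there is one. The one-body terms from pair creation have the favorable sign and have been dropped.

Let $q\in\mathcal Q$. Then $\|Z_q\phi_0\|=\|\mathbf 1-y\|$ and $|z_p|\le2$. Since $y=1$ on $\mathcal A_q$, we have $z_p=0$ whenever $p$ is active and $e_{p'}>e_p$. Thus $z_p\ne0$ requires $|q|<e_p$ or $e_{p'}\le e_p$. These transfers form a set of area at most $C(e_p^2+e_p)$. By (2.2), the total coefficient of $n_p$ is at most $C\alpha w_p$.

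For $q\notin\mathcal Q$ we have $\|Z_q\phi_0\|^2=\#\mathcal L_q$ and $|z_p|\le1$. These transfers cost at most $CV\alpha^3+C\alpha^2\langle\mathcal N\rangle$. ∎

*Remark 4.7.* This is where the active space is needed. Without $\mathcal A_q$, discarding $Z_q^*Z_q$ would cost at least a multiple of $\alpha\mathcal N$. Near the Fermi circle the kinetic energy cannot compensate for this, and the resulting error $\alpha^2V$ would be as large as the whole correlation energy.

*Proof of Proposition 4.2.* We have $\langle F-\tilde F\rangle=K\alpha V\mathsf w-(1+K^2)\alpha^2\langle\mathcal N\rangle$. For small $\alpha$, all the terms proportional to $\mathcal N$ add up to at most $\alpha^{2-3\beta}\langle\mathcal N\rangle$. Treating the orbitals with $e_p\le\alpha^{2-6\beta}$ separately, we find

$$
\alpha^{2-3\beta}\langle\mathcal N\rangle\le\alpha V\mathsf w+CV\alpha^{4-9\beta}\le\alpha V\mathsf w+CV\alpha^3 .
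$$

We add Lemmas 4.5 and 4.6 and choose $K$ so large that all terms containing $\mathsf w$ are absorbed. By (3.2), applied to $\tilde F$, and by (4.2),

$$
\langle F+W\rangle\ge\sum_{q\in\mathcal Q}\frac1{2\pi}\int_0^\infty\varphi(g\tilde\chi_q)\,d\omega+\frac12\sum_{q,\mu,\nu}(\lambda_\mu+\lambda_\nu)\,t^0_{\mu\nu}(t^0)^{\rm x}_{\mu\nu}-CV\alpha^3. \tag{4.6}
$$

We insert the lower bound on $t^0$, divide by $V$, and let $L\to\infty$, $\Lambda\to\infty$ and $s\to0$ in this order. Lemma 3.2 justifies dominated convergence.

Since $\lambda_\mu+\lambda_\nu\le\Delta+C\alpha^2$, the second term is at least

$$
\frac{\alpha^2}2\int_q\int_{\mu,\nu}\frac{\delta_{\sigma_\mu\sigma_\nu}}{|q||q'|\Delta}\Big(1-\frac{C\alpha}{|q|}-\frac{C\alpha}{|q'|}-\frac{C\alpha}{\Delta^{1/2}}\Big).
$$

Here $C\ge M$ accounts for the omitted small transfers. By Lemma 3.2(iii) and the symmetry between $q$ and $q'$, this is the exchange part of $\alpha^2\mathcal E_2$ up to $O(\alpha^3)$.

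In the first term we have $|\ln(\lambda_\mu/\varepsilon_\mu)|\le C\alpha(1+\varepsilon_\mu^{-1/2})$. Hence

$$
\int_0^\infty|\tilde\chi_q-\chi_q|\,d\omega\le\pi\int_\mu|\ln(\lambda_\mu/\varepsilon_\mu)|\le C\alpha\min(|q|,1)^{1/2}.
$$

As $|\varphi'(x)|\le x$, replacing $\tilde\chi_q$ by $\chi_q$ costs $O(\alpha^3)$. We then use $\varphi(x)\ge-x^2/2+x^3/3-x^4/4$ and (3.4). The quartic term is at most $C\int_{|q|\ge\alpha}g^4|q|\,dq\le C\alpha^3$.

The right side of (4.6) is therefore at least $\mathfrak e_{\rm c}-C\alpha^3$ per area. In (2.1) we have $\Sigma_p\ge0$, $N-N_0=o(V)$ and $\mathcal N\le CV$. The proposition follows. ∎

### 4.2. Upper Bound

**Proposition 4.8.** We have $\mathfrak e_+\le\mathfrak e_{\rm HF}+\mathfrak e_{\rm c}+C\alpha^3$.

We return to $g=\alpha/|q|$. For a small absolute constant $\delta>0$, put

$$
\kappa=\alpha^\delta,\qquad\eta=\kappa\alpha,\qquad\ell=\kappa^{-2}\alpha^{-1},\qquad n=\lceil\kappa^{-5}\rceil .
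$$

We first assume $L\in\ell\mathbb N$ and divide the torus into cells of side $\ell$. The admissible error per cell is $C\ell^2\alpha^3$.

We write $X\preceq Y$ if $X\le C_\delta\kappa^{-C}Y$ with an exponent $C$ independent of $\delta$. A quantity $\preceq\alpha^{3/2}$ is called *negligible*. For small $\delta$ it is below the admissible error.

The *cell orbitals* have momenta in $\frac{2\pi}\ell\mathbb Z^2$ with $\big||k|-1\big|\ge\eta$ and $|k|\le1/\alpha$. In this subsection, sums over orbitals and transitions refer to them. For $\mu,\nu\in\mathcal L_q$, let $\mathsf d$ be the smallest distance of the four momenta to the unit circle. Then $\eta\le\mathsf d\le\min(1,|q|,|q'|)$.

Moving the momenta by $O(1/\ell)$ changes $|q|$, $|q'|$ and each $e_p$ by a relative amount $O(1/(\ell\mathsf d))\le C\kappa$. The positive lattice sums below are therefore at most $1+C\kappa$ times the corresponding integrals, with the cutoff in $q$ halved.

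Let $0\le j\le1$ be a product of two even smooth functions, supported in the cell $[-\ell/2,\ell/2]^2$. We take $j=1$ outside a boundary layer of width $1$, with derivatives bounded uniformly in $\ell$. Let $u_p$ be the projection of $\ell^{-1}j(x)e^{ik_p\cdot x}$ onto the virtual or occupied space of the large torus, according to the type of $p$. For $\mu=(A,I)$ and $\nu=(B,J)$ in $\mathcal L_q$, define

$$
G_{\mu\nu}=\iint v(x-y)\,\bar u_Au_I(x)\;u_B\bar u_J(y)\,dx\,dy .
$$

The matrix $G_q=(G_{\mu\nu})$ is real and positive semidefinite.

**Lemma 4.9.** We have $1-\|u_p\|^2\le C\kappa$ and $\|u_p\|_\infty\le C\mathsf L^2/\ell$. With $e$ and $w$ acting as Fourier multipliers,

$$
\langle u_p,eu_p\rangle\le e_p+C\langle k_p\rangle\mathsf L/\ell,\qquad\langle u_p,wu_p\rangle\le Cw_p .
$$

Furthermore,

$$
G_{\mu\nu}=\frac{g(q)}{\ell^2}\Big(1+O\Big(\frac{\mathsf L^5}{\ell\mathsf d}\Big)\Big). \tag{4.7}
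$$

*Proof.* We have $|\hat j|\le Ch$, where $h(\xi)=\prod_{i=1,2}(\ell^{-1}+|\xi_i|)^{-1}\langle\xi_i\rangle^{-4}$. This function satisfies $\int h\le C\mathsf L^2$ and $h*h\le C\mathsf L^2h$. The measure $\ell^{-2}h^2d\xi$ has first moment $O(\mathsf L/\ell)$, second moment $O(1/\ell)$, and mass at most $C/(\ell y)$ on $|\xi|\ge y$. The bounds on $u_p$ follow, the last one by Jensen's inequality.

We expand the four factors in $G_{\mu\nu}$ into plane waves with momentum shifts $\xi^1,\dots,\xi^4$. Then $\ell^2G_{\mu\nu}$ is the integral of $g(q+\xi^1-\xi^2)$ against a signed measure, restricted to the shifts that take no momentum across the unit circle.

The unrestricted measure has total mass $\ell^{-2}\int j^4=1-O(1/\ell)$. The marginals of its absolute value, in each $\xi^i$ and in $\xi^1-\xi^2$, are at most $C\mathsf L^4\ell^{-2}h^2$. The excluded shifts thus have absolute mass at most $C\mathsf L^4/(\ell\mathsf d)$. It remains to prove

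$$
\int|g(q+\xi)-g(q)|\,\ell^{-2}h(\xi)^2d\xi\le\frac{C\mathsf L\,g(q)}{\ell|q|}.
$$

Where $|q+\xi|\ge|q|/2$, the difference is at most $2g(q)|\xi|/|q|$, and we use the first moment. Elsewhere one coordinate of $\xi$ has modulus at least $|q|/3$, so its factor in $h^2$ is at most $C/|q|^2$. Integrating $1/|q+\xi|$ over that coordinate leaves a logarithmic singularity. The integral over the other coordinate is then $O(\ell\mathsf L)$. ∎

On the Fock space of the cell excitations, with vacuum $\phi_0$, we define

$$
t_{\mu\nu}=1_{|q|\ge M\alpha}\frac{G_{\mu\nu}}\Delta\ge0,\qquad T=-\frac12\sum_{q,\mu,\nu}t_{\mu\nu}b_\mu^*b_{\bar\nu}^*,\qquad\Phi=\mathcal Z^{-1}\sum_{i=0}^n\frac{T^i}{i!}\phi_0 .
$$

Here $\mathcal Z$ normalizes $\Phi$, and $M$ is again a large constant. The state $\Phi$ has zero total momentum, charge and spin projection. Its number of excitations is a multiple of four.

Let $d_p=[c_p,T]$ and $m_p=\|d_p\phi_0\|^2$. Each $d_p$ is a cubic creation operator, and the vectors $d_p\phi_0$ are mutually orthogonal. By Lemma 3.2, the sum of $\Delta t_{\mu\nu}^2$ over the double excitations containing a given orbital is at most $C\alpha^2\mathsf L$. Together with the same lemma, this gives

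$$
e_pm_p\le C\alpha^2\mathsf L,\qquad m_p\preceq\alpha,\qquad\sum_pm_p\le C\ell^2\alpha^2\mathsf L,\qquad\sum_pw_pm_p\le C\ell^2\alpha^2. \tag{4.8}
$$

For a two-particle vector $\psi$, let $c^*(\psi)$ create $\psi$ from the vacuum. We define two-body density matrices by

$$
\langle\psi,\Gamma\psi\rangle=\|c(\psi)\Phi\|^2,\qquad\langle\psi,\Gamma^0\psi\rangle=\|c(\psi)T\phi_0\|^2 .
$$

They split into blocks $\Gamma_q$ and $\Gamma^0_q$ of total momentum $q$. Put $\gamma_q=\max(\|\Gamma_q\|,\|\Gamma_{-q}\|)$ and $m=\operatorname{diag}(m_p)$.

**Lemma 4.10.** For large $M$ and small $\delta$, we have $\gamma_q\le Cg^21_{|q|\ge M\alpha}+\alpha^{1/2}$ and

$$
\Gamma_q\le(1+\kappa)(1+\gamma_q)\Gamma_q^0+Cn^6\kappa^{-1}\,m\otimes m. \tag{4.9}
$$

Moreover, $\langle n_p\rangle_\Phi\le Cm_p$, and $\operatorname{tr}\Gamma_q\preceq\alpha$ for $|q|<M\alpha$. The last summand $\Phi_n$ of $\Phi$ satisfies $\|\Phi_n\|^2\le2^{1-n}$.

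*Proof.* The trace of $\Gamma_q^0$ is at most $C\sum t_{\mu\nu}^2$, summed over the double excitations in which two of the four excitations have total momentum $q$. If these two form $\mu$ or $\bar\nu$, the sum is at most $Cg(q)^21_{|q|\ge M\alpha}$, by $\Delta^2\ge\varepsilon_\mu\varepsilon_\nu$ and Lemma 3.2. Otherwise $\mu$ determines $\nu$ up to boundedly many choices, and the sum is at most $C\alpha^2\mathsf L/\eta\preceq\alpha$. In particular, $\|\Gamma^0\|\le1/16$ for large $M$.

Let $\Phi_i$ be the summands of $\Phi$. Let $\psi$ have momentum $q$, and put $\psi'=c(\psi)T\phi_0$. From $c_p\Phi_i=d_p\Phi_{i-1}$ we obtain

$$
c(\psi)\Phi_i=c^*(\psi')\Phi_{i-1}+\sum_{x<y}\bar\psi_{xy}\,d_yd_x\Phi_{i-2}.
$$

The last operator creates six excitations. By orthogonality, its kernel has norm at most $C\|(m\otimes m)^{1/2}\psi\|$. Also $[c(\psi'),c^*(\psi')]\le\|\psi'\|^2$. Since different particle numbers are orthogonal,

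$$
\|c(\psi)\Phi\|\le(1+\gamma_q)^{1/2}\|\psi'\|+Cn^3\|(m\otimes m)^{1/2}\psi\| .
$$

Squaring gives (4.9). Taking the supremum over unit vectors of momentum $\pm q$ and solving for $\gamma_q$ gives the bound on $\gamma_q$. The trace bound follows from (4.8) and (4.9).

For a cubic creation operator $d$, Wick's theorem reads

$$
d^*d=\|d\phi_0\|^2-O_1+\sum_xc^*(c_xd\phi_0)\,c(c_xd\phi_0)-dd^*, \tag{4.10}
$$

where $O_1\ge0$ is the second quantization of the one-body density matrix of $d\phi_0$. Hence $\langle n_p\rangle_\Phi\le\|d_p\Phi\|^2\le(1+3\|\Gamma\|)m_p$.

All these bounds also hold with $2T$ in place of $T$. In that state the mean number of excitations is at most $C\kappa^{-4}\mathsf L\le n$. Markov's inequality gives

$$
\sum_{i\le n}4^i\|\Phi_i\|^2\le2\sum_{i<n/2}4^i\|\Phi_i\|^2\le2^{n+1},
$$

which proves the last claim. ∎

We next evaluate the main part of the energy of a cell. Put

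$$
W_4=\frac12\sum_{q,\mu,\nu}G_{\mu\nu}b_\mu^*b_{\bar\nu}^*,\qquad W_2=\sum_{q,\mu,\nu}G_{\mu\nu}b_\mu^*b_\nu .
$$

**Lemma 4.11.** We have $\langle F+W_4+W_4^*+W_2\rangle_\Phi\le\ell^2(\mathfrak e_{\rm c}+C\alpha^3)$.

*Proof.* The part of $W_4$ with $|q|<M\alpha$ has an expectation of modulus at most

$$
\sum_{|q|<M\alpha}\sum_\mu\|b_\mu\Phi\|\,\Big\|\sum_\nu G_{\mu\nu}b^*_{\bar\nu}\Phi\Big\|\le C\sum_{|q|<M\alpha}(\operatorname{tr}\Gamma_q)^{1/2}\|G_q\|_{\rm HS}.
$$

This is negligible, since $\|G_q\|_{\rm HS}\le C\alpha$ and the number of terms is $\preceq1$.

The rest of $W_4$ equals $-[F,T]=-\sum_pe_pc_p^*d_p$. Together with its adjoint and $F$, it has expectation

$$
\sum_pe_p\|(c_p-d_p)\Phi\|^2-\sum_pe_p\|d_p\Phi\|^2 .
$$

The first sum is negligible because $(c_p-d_p)\Phi=-d_p\Phi_n$. In the second we insert (4.10) and drop its nonnegative two-body term. After summation with weights $e_p$, the one-body and three-body operators have norm at most $C\alpha^2\mathsf L$ on their respective few-particle spaces. This follows from (4.8), the estimate preceding it, and the orthogonality of the $d_p\phi_0$. Their expectations are thus at most $Cn^3\alpha^2\mathsf L$, which is negligible. By (3.2), there remains

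$$
-\sum_pe_pm_p=-\frac12\sum_{q,\mu,\nu}\Delta\,t_{\mu\nu}(t_{\mu\nu}-t^{\rm x}_{\mu\nu}).
$$

We replace $G$ by $g/\ell^2$ and the sum by an integral. By (4.7) and $2g(q)g(q')\le g(q)^2+g(q')^2$, the error per area is at most

$$
\frac{C\mathsf L^5}\ell\int_q1_{|q|\ge\alpha}\,g^2\int_{\mu,\nu}\frac{1_{\mathsf d\ge\eta/2}}{\mathsf d\,\Delta}\le\frac{C\alpha^2\mathsf L^7}\ell\le C\alpha^3 .
$$

The positive exchange integral can be extended to its full domain. In the direct integral, the missing regions $|q|\le2M\alpha$ and $|q|\ge1/(2\alpha)$ contribute $O(\alpha^3)$. The rest of the region $\mathsf d\le2\eta$ contributes $O(\alpha^2\eta\mathsf L)$. Hence

$$
\langle F+W_4+W_4^*\rangle_\Phi\le\ell^2(\alpha^2\mathcal E_2+C\alpha^3).
$$

Finally, $\langle W_2\rangle_\Phi=\sum_q\operatorname{tr}(G_q\Gamma_q)$, and $G_q\ge0$ allows us to insert (4.9). The term with $m\otimes m$ is negligible, since $G_{\mu\mu}\preceq\alpha^2$ and $\sum_pm_p\preceq1$. All entries of $G$, $t$ and $t^{\rm x}$ are nonnegative, so (3.2) gives

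$$
\operatorname{tr}(G_q\Gamma_q^0)\le\sum_{\mu,\mu',\nu}G_{\mu\mu'}\big(t_{\mu\nu}t_{\mu'\nu}+t^{\rm x}_{\mu\nu}t^{\rm x}_{\mu'\nu}\big).
$$

The exchange term contributes at most $C\ell^2\alpha^3$, by the last integral in Lemma 3.2(iii). By (3.4), the direct term contributes at most

$$
\ell^2(1+C\kappa\mathsf L^5)\int_q1_{|q|\ge\alpha}\,(1+Cg^2)\,g^3r\le\ell^2\Big(\int_q1_{|q|\ge\alpha}\,g^3r+C\alpha^3\Big).\qquad∎
$$

*Proof of Proposition 4.8.* We place a copy of $\Phi$ in each cell $z$. The functions $\ell^{-1}j(x-z)e^{ik_p\cdot(x-z)}$, with their spins, have Gram matrix at most $1$. The map $\mathcal J$ that sends the excitation $(z,p)$ to the particle or hole with orbital $u_p(\cdot-z)$ is therefore a contraction.

We represent the physical excitation operators by

$$
c_{\rm cells}(\mathcal J^*\psi)+c_{\rm aux}\big((1-\mathcal J\mathcal J^*)^{1/2}\psi\big),
$$

with auxiliary fermions in their vacuum; compare [16]. This defines a mixed state on the electron Fock space. In normal-ordered expectations, the electron field is simply replaced by $\sum_{z,p}u_p(x-z)a_{z,p}$. We evaluate (2.1) in this state.

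*One-body terms.* By Lemmas 4.9 and 4.10 and by (4.8), the terms with $e_p$ and $\Sigma_p$ contribute at most $\langle F\rangle_\Phi+C\ell^2\alpha^3$ per cell.

*Interaction within one cell.* Only momentum-conserving terms contribute. Terms that change the number of excitations by two vanish. We are left with $W_4+W_4^*+W_2$ and the interaction $\pm v(x-y)$ between excitations. The latter is at most $\operatorname{tr}(U\Gamma)$, where $U\ge0$ is the compression of $|v(x-y)|$ by the orbitals $u_p$.

Lemma 3.2(i) gives $\int|k-k'|^{-1}w(k')^{-1}dk'\le C$. By the Schur test and $v\ge-C\alpha/L$,

$$
|v(x-y)|\le C\alpha\,w(-i\nabla_x) \tag{4.11}
$$

as quadratic forms. Thus $\operatorname{tr}(U\Gamma^0)\le C\alpha\sum_pw_pm_p\le C\ell^2\alpha^3$. The diagonal entries of $U$ are at most $C\alpha\max_p\|u_p\|_\infty\preceq\alpha^2$, so the second term of (4.9) is negligible.

*Interaction between cells.* Let $\gamma^z$ be the change of the one-body density matrix caused by cell $z$, and let $\rho^z$ be its density. These terms equal

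$$
\frac12\sum_{z\ne z'}\iint v(x-y)\big(\rho^z(x)\rho^{z'}(y)-\gamma^z(x,y)\overline{\gamma^{z'}(x,y)}\big)\,dx\,dy,
$$

with spins summed. In the direct part we may add the nonnegative terms $z=z'$. The total density is $\ell$-periodic, so the result per cell is $\frac1{2\ell^2}\sum_{q\in\frac{2\pi}\ell\mathbb Z^2}g(q)|\hat\rho^{\,0}(q)|^2$. Since $|\hat\rho^{\,0}|\le Cn\ell^{-2}h*h$, this is $\preceq\alpha/\ell$ and hence negligible.

In the exchange part, the sum over all $z,z'$ is at most $o(V)$, because $v\ge-C\alpha/L$. Removing the terms $z=z'$ costs at most $C\alpha\operatorname{tr}\big(w(\gamma^0)^2\big)\le C\ell^2\alpha^3$ per cell, by (4.11).

*The density.* The state $\Phi$ has equally many particles and holes. By Lemma 4.9 and (4.8), the mean density tends to $\rho_0(1+\zeta)$ with $|\zeta|\le C\kappa\alpha^2\mathsf L\le\alpha^2$. Write the kinetic and interaction energies per area as $\rho_0/2+\rho_0\zeta+\mathsf T$ and $\mathsf W$. With Lemma 4.11, we have shown, up to $o(1)$, that

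$$
\rho_0/2+\mathsf T+\mathsf W\le\mathfrak e_{\rm HF}+\mathfrak e_{\rm c}+C\alpha^3,\qquad\mathsf T=O(\alpha^2),\qquad\mathsf W=O(\alpha).
$$

The same decomposition into cells, with $v$ replaced by $1$, shows that the electron number has variance $O(V)$. This number never exceeds $N_0+4nV/\ell^2\le CV$.

*Fixing the electron number.* Now let $L\to\infty$ and $N/L^2\to\rho_0$ arbitrarily. We construct the state on a torus of side $L'\in\ell\mathbb N$, chosen so that the mean electron number is $N+N^{3/4}+O(N^{1/2})$. By Chebyshev's inequality, the number lies in $[N,N+2N^{3/4}]$ with probability tending to one.

We condition on this event and trace out the surplus electrons. In every sector the kinetic energy is nonnegative and the interaction is at least $-C\alpha N$. The partial trace multiplies each by $1+o(1)$. Both operations therefore raise either energy by at most $o(N)$.

Finally, we rescale the torus to side $L$. Since $(L'/L)^2\to(1+\zeta)^{-1}$, the energy per area is at most

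$$
\frac{\rho_0/2+\rho_0\zeta+\mathsf T}{(1+\zeta)^2}+\frac{\mathsf W}{(1+\zeta)^{3/2}}+o(1)=\frac{\rho_0}2+\mathsf T+\mathsf W+O(\alpha^3)+o(1).\qquad∎
$$

*Proof of Theorem 4.1.* Propositions 4.2 and 4.8 give $\mathfrak e_\pm=\mathfrak e_{\rm HF}+\mathfrak e_{\rm c}+O(\alpha^3)$. We insert Lemma 3.3 and multiply by $\pi k_F^2$. Since

$$
\pi k_F^2\alpha^2=16\pi^3,\qquad\pi k_F^2\alpha^3=32\sqrt2\,\pi^4r_s,\qquad\mathsf L=-\ln r_s+O(1),
$$

the theorem follows. ∎

## 5. Concluding Remarks and Outlook

Theorem 4.1 proves the Rajagopal–Kimball expansion with its predicted remainder. The lower bound holds for every state, so it requires no assumption on the symmetry or the Fermi-liquid character of the ground state. The active orbitals enter through the triangular solution of (4.1). This solution leaves the ring energy unchanged and makes the error in Lemma 4.6 vanish at the Fermi circle, up to order $\alpha^2$.

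We have not determined the coefficient of $r_s$. Doing so would require an exact treatment of the transfers $|q|\sim\alpha$ and of the third-order terms that we only bounded. Our trial state also does not reach the $r_s\ln r_s$ term in three dimensions. It relies on the fact that, in the plane, a cell with negligible boundary energy still contains few excitations.
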